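\documentclass{amsart}

\usepackage{amssymb}
\usepackage{tikz}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{claim}[equation]{Claim}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\eref}[1]{(\ref{e.#1})}
\newcommand{\tref}[1]{Theorem \ref{t.#1}}
\newcommand{\lref}[1]{Lemma \ref{l.#1}}
\newcommand{\clref}[1]{Claim \ref{cl.#1}}
\newcommand{\fref}[1]{Figure \ref{f.#1}}
\newcommand{\sref}[1]{Section \ref{s.#1}}

\numberwithin{equation}{section}
\numberwithin{figure}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}

\title[A short proof of Anderson--Bernoulli localization]{A short proof of localization near the edge for the Anderson--Bernoulli model on the lattice}
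\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We give a short and self-contained proof of the theorem of Ding--Smart that, near the bottom of the spectrum, the Anderson--Bernoulli model on $\Z^2$ is localized and its resolvent on a large square decays exponentially with high probability. The proof needs no unique continuation theorem, no Sperner theorem, and no free sites. We sweep across a cube and show that each fresh hyperplane of potential has a fixed chance of removing one resonance. The argument is the same in every dimension, and it improves the failure probability from a power of the side length to a stretched exponential.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Anderson localization}

Fix a dimension $d \geq 1$ and a disorder strength $\delta > 0$. The Anderson--Bernoulli Hamiltonian is the operator
\begin{equation*}
H = -\Delta + \delta V
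\end{equation*}
on $\ell^2(\Z^d)$. Here $(\Delta u)(x) = \sum_{y \sim x} (u(y) - u(x))$, the sum running over nearest neighbors, and $V$ is multiplication by independent random variables $V_x$ that are uniform on $\{0,1\}$.

Following \cite{DS}, we say that $H$ has Anderson localization in an interval $I$ if every polynomially bounded $\psi : \Z^d \to \R$ that solves $H \psi = \lambda \psi$ for some $\lambda \in I$ decays exponentially. This forces the spectrum in $I$ to be pure point; see \cite[Section 7]{Kirsch}. The bottom of the spectrum is almost surely $0$, and we give a new proof of the following result.

\begin{theorem}
\label{t.localization}
There is an $\ep > 0$, depending on $d$ and $\delta$, for which $H$ almost surely has Anderson localization in $[0,\ep]$.
\end{theorem}

\subsection{Background}

When the potential has a bounded density, localization near the edge follows from multiscale analysis \cite{FS, vDK} or from fractional moments \cite{AM}. Both methods control resonances by averaging over a single site, which is not possible for a two-point law. \tref{localization} was obtained in four stages.

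\begin{itemize}
\item For $d = 1$ it is due to Carmona--Klein--Martinelli \cite{CKM}, who treat all energies. Klein--Lacroix--Speis \cite{KLS} extended this to strips of fixed width.
\item For $d = 2$ it is due to Ding--Smart \cite{DS}.
\item For $d = 3$ it is due to Li--Zhang \cite{LZ}.
\item For $d \geq 4$ it is due to Li--Liu--Zhang \cite{LLZ}, whose recent proof applies to all $d \geq 2$ and also gives dynamical localization.
\end{itemize}

The last three proofs, like the extensions of Li \cite{Li} and Hurtado \cite{Hurtado}, use the framework that Bourgain--Kenig \cite{BK} developed in the continuum. A set of unsampled ``free'' sites is carried from scale to scale. A quantitative unique continuation theorem shows that many free sites influence each resonant eigenvalue. An eigenvalue variation and a version of Sperner's theorem then give a Wegner estimate. To succeed in a cube of side $L$, this scheme needs many more than $L^{d/2}$ influential sites, and finding them is the hardest step in \cite{DS, LZ, LLZ}.

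Two papers that avoid unique continuation are closer in spirit to this one. Imbrie \cite{Imbrie} proved localization at large disorder when the potential takes sufficiently many values. He uses Schur complements, and he breaks up a group of resonant eigenvalues gradually, using one influential site in each of a sequence of annuli. Liu--Shi--Zhang \cite{LSZ} combined this with a martingale argument for a decreasing eigenvalue count, and proved localization for Bernoulli perturbations of hierarchical potentials. The idea of removing resonances one at a time belongs to these works. Their annuli grow geometrically, which allows about $\log L$ attempts at scale $L$. We make attempts at equally spaced hyperplanes, so that their number is a power of $L$.

\subsection{Resolvent estimate}

As in \cite{DS}, the main theorem is a bound on the resolvent at a fixed energy. Write $H_Q$ for the restriction of $H$ to $Q$ with zero boundary values, and $|x|$ for the $\ell^\infty$ norm of $x \in \Z^d$.

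\begin{theorem}
\label{t.main}
Let $\kappa = 1/(4d+28)$. There are $\alpha > 1 > \ep > 0$, depending on $d$ and $\delta$, such that
\begin{equation*}
\P\left[ |(H_Q - E)^{-1}(x,y)| \leq e^{\sqrt L - \ep |x-y|} \mbox{ for all } x, y \in Q \right] \geq 1 - e^{-L^\kappa}
\end{equation*}
whenever $E \in [0,\ep]$ and $Q \subseteq \Z^d$ is a cube of side length $L \geq \alpha$.
\end{theorem}

The main theorem of Ding--Smart \cite[Theorem 1.4]{DS} is the case $d = 2$ and $\delta = 1$, with the Euclidean norm, the prefactor $e^{L^{1-\ep}}$, and the probability $1 - L^{-\gamma}$ for any given $\gamma < 1/2$. It follows from \tref{main} by decreasing $\ep$ and increasing $\alpha$. The stronger probability bound also allows a direct deduction of \tref{localization}, which we give in \sref{localization}.

\subsection{Outline}

We pass from a scale $\ell$ to a scale $L$ that is a large power of $\ell$. View an $L$-cube as a stack of layers, so that the eigenvalue equation becomes a three-term recursion for vectors. We show that all solutions that vanish on one face are likely to grow exponentially toward the opposite face. As in dimension one, this controls both the size and the decay of the resolvent, and no separate Wegner estimate is needed.

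To prove growth, we single out equally spaced layers, called walls, and condition on the potential between them. Gaussian elimination from left to right produces a symmetric matrix $D_j$ on the $j$th wall. The obstruction to growth is the number $k_j$ of very small eigenvalues of $D_j$. It obeys three rules.

\begin{itemize}
\item It is at most the total volume of the bad $\ell$-cubes.
\item It does not increase at a wall with no defective cube nearby.
\item If it is positive, then with probability at least $1/3$ the next wall either decreases it or has a defective cube nearby.
\end{itemize}

Since there are few defects, $k_j = 0$ at nearly every wall.

The third rule is the main point. If all the small eigenvalues survive, then a single number $\langle f, A^{-1} f \rangle$ must be close to a value determined by the past, where $A$ is a fixed matrix plus the potential on the wall. In \sref{anti} we show by double counting that this has probability at most $2/3$. Since $f$ is normalized afresh at each wall, we never ask how large an eigenfunction is there, or on how many sites. All that remains of unique continuation is the fact that the recursion can be run in either direction.

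The new arguments are in Sections \ref{s.anti} and \ref{s.growth}. Sections \ref{s.geometric} and \ref{s.principal} contain standard estimates, and \sref{multiscale} closes the induction. \sref{localization} is an easy form of the energy elimination in \cite{BK, GK}. No result from the papers cited above is used in the proofs.

\section{Preliminaries}

\subsection{Boxes and restrictions}

A box is a product of $d$ finite intervals of integers, and an $L$-cube is a box whose intervals each have $L$ elements. For finite $X \subseteq \Z^d$, let $H_X = 1_X H 1_X$ act on $\R^X$, and let $R_X = (H_X - E)^{-1}$.

\subsection{Energy}

Until the end of \sref{multiscale}, we fix $\ep \in (0,1/2]$ and $E \in [0,\ep]$. We assume that $E$ is not an eigenvalue of $H_X$ for any finite $X$ and any $V : X \to \{0,1\}$, so that every $R_X$ exists. This excludes countably many energies, which we recover by a limit in the proof of \tref{main}.

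\subsection{Notation}

The constants $C > 1 > c > 0$ may change from line to line. They depend only on $d$ and $\delta$, and in particular not on $\ep$ or $E$. We write $\| \cdot \|$ for the Euclidean norm of a vector and the operator norm of a matrix. We set
\begin{equation*}
a = 2d + 14, \quad \mbox{so that} \quad \kappa = 1/(2a).
\end{equation*}

\begin{definition}
An $L$-cube $Q$ is good if
\begin{equation*}
|R_Q(x,y)| \leq e^{\sqrt L - (\ep + L^{-1/4}) |x-y|} \quad \mbox{for all } x, y \in Q,
\end{equation*}
and bad otherwise. The probability that an $L$-cube is bad is denoted $p_L$.
\end{definition}

\section{Anticoncentration}
\label{s.anti}

We show that a diagonal matrix element of a resolvent cannot concentrate near one value. For $v \in \{0,1\}^n$, let $v^x$ be the neighbor of $v$ obtained by flipping the coordinate $x$, and let $v^{xy} = (v^x)^y$.

\begin{lemma}
\label{l.anti}
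If
\begin{enumerate}
\item $B$ is a real symmetric $n \times n$ matrix and $A_v = B + \delta \diag(v)$ for $v \in \{0,1\}^n$
\item $f \in \R^n$ is a unit vector and $t \in \R$
\item $\theta \geq n + 5 + \delta + \delta^{-1}$ and $\rho = \theta^{-7(2 + \log_2 n)}$
\item $\mathcal A \subseteq \{0,1\}^n$, and $\|A_z\|, \|A_z^{-1}\| \leq \theta$ whenever $z$ is in $\mathcal A$ or has a neighbor in $\mathcal A$
\item $|\langle f, A_v^{-1} f \rangle - t| \leq \rho$ for all $v \in \mathcal A$,
\end{enumerate}
then $|\mathcal A| \leq \frac23 \cdot 2^n$.
\end{lemma}

\begin{proof}
We only consider points $z$ as in (4). For these, put $u_z = A_z^{-1} f$ and $\varphi(z) = \langle f, u_z \rangle - t$. Suppose $z$ and $z'$ differ exactly on the set $I$. The matrix $W = A_{z'} - A_z$ is diagonal, with entries $\pm \delta$ on $I$ and $0$ elsewhere, and
\begin{equation*}
u_z - u_{z'} = A_{z'}^{-1} W u_z, \qquad \varphi(z) - \varphi(z') = \langle u_{z'}, W u_z \rangle.
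\end{equation*}
By the first identity and symmetry, each of $\|u_z\|_{\ell^2(I)}$ and $\|u_{z'}\|_{\ell^2(I)}$ is at most $1 + \delta \theta \leq \theta^2$ times the other. The second identity therefore gives
\begin{equation}
\label{e.upper}
|\varphi(z) - \varphi(z')| \leq \delta \theta^2 \sum_{x \in I} u_z(x)^2
\end{equation}
and, when $I = \{x\}$,
\begin{equation}
\label{e.lower}
|\varphi(z) - \varphi(z^x)| \geq \delta \theta^{-2} u_z(x)^2.
\end{equation}

\begin{claim}
\label{cl.one}
If $v \in \mathcal A$, then $|\varphi(v^x)| \geq \theta^{-7}$ for some $x$.
\end{claim}

Since $\|u_v\| \geq \theta^{-1}$ and $n \leq \theta$, there is an $x$ with $u_v(x)^2 \geq \theta^{-3}$. By \eref{lower}, $|\varphi(v^x)| \geq \theta^{-6} - \rho \geq \theta^{-7}$.

\begin{claim}
\label{cl.square}
If $v, v^{xy} \in \mathcal A$, then $|\varphi(v^x)| \leq \theta^5 \max \{ |\varphi(v^y)|, \rho \}$.
\end{claim}

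We may assume $x \neq y$. Put $z = v^y$, so that $z^x, z^y \in \mathcal A$ and $z^{xy} = v^x$. By \eref{upper} and \eref{lower},
\begin{equation*}
\begin{aligned}
|\varphi(z) - \varphi(z^{xy})|
& \leq \theta^4 \left( |\varphi(z) - \varphi(z^x)| + |\varphi(z) - \varphi(z^y)| \right) \\
& \leq 2 \theta^4 (|\varphi(z)| + \rho).
\end{aligned}
\end{equation*}
The claim follows because $1 + 4 \theta^4 \leq \theta^5$.

\begin{claim}
\label{cl.weights}
Let $\deg(z)$ be the number of neighbors of $z$ in $\mathcal A$. If $v \in \mathcal A$, then
\begin{equation*}
\sum_{x \,:\, v^x \notin \mathcal A} \frac{1}{\deg(v^x)} \geq \frac12.
\end{equation*}
\end{claim}

Let $N_i = \{ x : |\varphi(v^x)| \geq \theta^{-7i} \}$. \clref{one} gives $1 \leq |N_1| \leq |N_2| \leq \cdots \leq n$. Hence $|N_{i+1}| \leq 2 |N_i|$ for some $1 \leq i \leq 1 + \log_2 n$, and this $i$ satisfies $\rho \leq \theta^{-7(i+1)}$. Let $x \in N_i$. Then $v^x \notin \mathcal A$ by (5). By \clref{square}, every $y$ with $v^{xy} \in \mathcal A$ belongs to $N_{i+1}$. Thus $\deg(v^x) \leq 2 |N_i|$, and the terms with $x \in N_i$ already add up to at least $1/2$.

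Now sum \clref{weights} over $v \in \mathcal A$. Each point outside $\mathcal A$ contributes a total of at most $1$ to the left-hand side, so $2^n - |\mathcal A| \geq |\mathcal A|/2$.
\end{proof}

\section{The geometric resolvent identity}
\label{s.geometric}

Suppose $B \subseteq X \subseteq \Z^d$ with $B$ finite, $u : X \to \R$, and $g = (H_X - E) u$. Restricting this equation to $B$ and applying $R_B$ gives
\begin{equation}
\label{e.identity}
u(x) = \sum_{y \in B} R_B(x,y) g(y) + \sum_{\substack{y \in B,\ z \in X \setminus B \\ y \sim z}} R_B(x,y) u(z) \quad \mbox{for } x \in B.
\end{equation}
We need two familiar consequences. Neither requires a bound on the resolvent near a bad cube.

\begin{lemma}
\label{l.geometric}
Suppose $\ell \geq C$, $m = \ep + \frac12 \ell^{-1/4}$, and $X$ is a box with all sides at least $\ell$.
\begin{enumerate}
\item If $u : X \to \R$ vanishes on every bad $\ell$-cube in $X$, then $\|u\|_\infty \leq e^\ell \|(H_X - E) u\|_\infty$.
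\item If $X$ contains no bad $\ell$-cube, then $|R_X(x,y)| \leq 2 e^{\sqrt \ell - m |x-y|}$ for $x, y \in X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $x \in X$ lies in an $\ell$-cube $B \subseteq X$ with $\dist(x, X \setminus B) \geq \ell/2$: center a cube at $x$ and slide it into $X$. Suppose $B$ is good. The second sum in \eref{identity} has at most $2d \ell^{d-1}$ terms, and in each of them
\begin{equation*}
|R_B(x,y)| \leq e^{\sqrt \ell + 1 - \frac14 \ell^{3/4}} e^{-m|x-z|}.
\end{equation*}
Since $\ell$ is large, it follows that
\begin{equation}
\label{e.local}
|u(x)| \leq e^{\sqrt \ell} \sum_{y \in B} e^{-m|x-y|} |g(y)| + \tfrac12 \max_{z \in X} e^{-m|x-z|} |u(z)|.
\end{equation}
In case (1), this also holds when $B$ is bad, because then $u(x) = 0$. Maximizing over $x$ gives $\|u\|_\infty \leq 2 \ell^d e^{\sqrt \ell} \|g\|_\infty$. In case (2), take $u = R_X(\cdot,y)$ and $M = \max_x e^{m|x-y|} |u(x)|$. Then \eref{local} and the triangle inequality give $M \leq e^{\sqrt \ell} + M/2$.
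\end{proof}

\section{Growth of solutions}
\label{s.growth}

\subsection{Statement}

Let $Q = \{1, \dots, L\}^d$ and $n = L^{d-1}$. We write a function on $Q$ as a list of vectors $u_r \in \R^n$, one for each layer $\{ x_1 = r \}$. In these coordinates $H_Q - E$ is block tridiagonal. Its off-diagonal blocks are $-I$, and its diagonal blocks $h_r$ satisfy $\|h_r\| \leq C$. By a solution we mean a sequence $u_0, \dots, u_{L+1} \in \R^n$ such that
\begin{equation}
\label{e.recursion}
u_{r-1} + u_{r+1} = h_r u_r \quad \mbox{for } 1 \leq r \leq L.
\end{equation}
Put $U_r = (u_r, u_{r+1}) \in \R^{2n}$. Since \eref{recursion} can be solved for either $u_{r-1}$ or $u_{r+1}$, a solution is determined by any one $U_r$, and
\begin{equation}
\label{e.apriori}
\|U_r\| \leq e^{C|r-s|} \|U_s\| \quad \mbox{for } 0 \leq r, s \leq L.
\end{equation}

\begin{theorem}
\label{t.growth}
If
\begin{enumerate}
\item $\ell \geq C$ and $\ell^a \leq L < (\ell+1)^a$
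\item $p_\ell \leq e^{-\ell^\kappa}$
\item $\tilde m = \ep + \frac13 \ell^{-1/4}$,
\end{enumerate}
then, with probability at least $1 - 2e^{-\ell}$, every solution with $u_0 = 0$ satisfies
\begin{equation*}
\|U_r\| \leq e^{C \ell^{d+6} - \tilde m (s-r)} \|U_s\| \quad \mbox{for } 0 \leq r \leq s \leq L.
\end{equation*}
\end{theorem}

We assume (1--3) throughout this section. Note that $n \leq \ell^C$. We set
\begin{equation*}
\theta = e^{\ell}, \qquad \eta = e^{-\ell^2}, \qquad w = \ell^3, \qquad m = \ep + \tfrac12 \ell^{-1/4}.
\end{equation*}

\begin{remark}
These parameters play the following roles.
\begin{center}
\begin{tabular}{rl}
$\theta$ & bound on resolvents away from defects \\
$\eta$ & threshold below which an eigenvalue is a resonance \\
$w$ & distance between walls \\
$\theta e^{-mw}$ & bound on the coupling between adjacent walls
\end{tabular}
\end{center}
Since $mw \geq \frac12 \ell^{11/4}$, they satisfy $\theta e^{-mw} \leq \eta \leq \theta^{-C \log \ell}$.
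\end{remark}

\subsection{Walls}

Let $J = \lfloor L/w \rfloor - 1$. For $1 \leq j \leq J$, wall $j$ is the layer $\{ x_1 = jw \}$. Write $Q(r,s) = \{ x \in Q : r < x_1 < s \}$, and consider the boxes
\begin{equation*}
S_j = Q(jw, (j+1)w), \qquad Y_j = Q((j-1)w, (j+1)w), \qquad X_j = Q(0, (j+1)w),
\end{equation*}
where we also allow $j = 0$ for the slab $S_j$. See \fref{walls}.

\begin{figure}[ht]
\begin{tikzpicture}[xscale=1.5,yscale=0.7]
\fill[lightgray] (3,0) rectangle (5,2);
\draw (0,0) rectangle (7,2);
\foreach \x in {1,...,6} { \draw[very thick] (\x,0) -- (\x,2); }
\draw (0.5,1) node {$S_0$};
\draw (3.5,1) node {$S_{j-1}$};
\draw (4.5,1) node {$S_j$};
\draw (4,2) node[above] {wall $j$};
\draw[<->] (0,-0.4) -- (5,-0.4);
\draw (2.5,-0.4) node[below] {$X_j$};
\end{tikzpicture}
\caption{Walls and slabs. The box $Y_j$ is shaded.}
\label{f.walls}
\end{figure}

Let $R_X[r,s]$ denote the block of $R_X$ with rows in layer $r$ and columns in layer $s$. If $r$ and $s$ are the first and last layers of $S_j$, we put $G_j = R_{S_j}[r,r]$, $T_j = R_{S_j}[r,s]$, and $G'_j = R_{S_j}[s,s]$. Every solution satisfies
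\begin{equation}
\label{e.slab}
u_{jw+1} = G_j u_{jw} + T_j u_{(j+1)w}, \qquad u_{(j+1)w-1} = T_j^* u_{jw} + G'_j u_{(j+1)w}.
\end{equation}
Substituting this into \eref{recursion} at wall $j$ gives
\begin{equation}
\label{e.reduced}
A_j u_{jw} = T_{j-1}^* u_{(j-1)w} + T_j u_{(j+1)w}, \quad \mbox{where } A_j = h_{jw} - G'_{j-1} - G_j.
\end{equation}
We next eliminate the walls from left to right, defining the symmetric matrices
\begin{equation}
\label{e.riccati}
D_1 = A_1, \qquad D_j = A_j - T_{j-1}^* D_{j-1}^{-1} T_{j-1}.
\end{equation}
Thus $A_j$ and $D_j$ are the Schur complements onto wall $j$ of $H_{Y_j} - E$ and $H_{X_j} - E$. In particular, they are invertible and
\begin{equation}
\label{e.schur}
A_j^{-1} = R_{Y_j}[jw,jw], \qquad D_j^{-1} = R_{X_j}[jw,jw].
\end{equation}
By \eref{reduced} and induction, every solution with $u_0 = 0$ satisfies
\begin{equation}
\label{e.step}
D_j u_{jw} = T_j u_{(j+1)w}.
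\end{equation}

\begin{definition}
Let $Z_j \subseteq \R^n$ be the span of the eigenvectors of $D_j$ with eigenvalue in $[-\eta,\eta]$. Let $k_j = \dim Z_j$ and $k_0 = 0$.
\end{definition}

\subsection{Defects}

To apply \lref{anti}, we need cubes that stay good after one flip.

\begin{definition}
A defect is an $\ell$-cube in $Q$ that is bad, or that becomes bad when the potential is flipped at some single site. Wall $j$ is clean if $Y_j$ contains no defect, and dirty otherwise.
\end{definition}

If wall $j$ is clean, then \lref{geometric}(2) applies to $S_{j-1}$, $S_j$, and $Y_j$. The norm of a block is at most $n$ times its largest entry, so
\begin{equation}
\label{e.clean}
\|G_j\|, \|A_j\|, \|A_j^{-1}\| \leq \theta \quad \mbox{and} \quad \|T_{j-1}\|, \|T_j\| \leq \theta e^{-mw} \leq \eta.
\end{equation}
These bounds persist when the potential is flipped at any one site.

\begin{lemma}
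\label{l.defects}
There is an event $\mathcal E$ with $\P[\mathcal E] \geq 1 - e^{-\ell}$ on which at most $3\ell$ walls are dirty and $k_j \leq 3^d \ell^{d+1}$ for all $j$.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the event that there do not exist $\ell$ pairwise disjoint defects. Flipping a given site preserves the law of $V$, so a given cube is a defect with probability at most $(1 + \ell^d) p_\ell$. Disjoint cubes are independent, and hence
\begin{equation*}
\P[\mathcal E^c] \leq \left( L^d (1 + \ell^d) e^{-\ell^\kappa} \right)^\ell \leq e^{-\ell}.
\end{equation*}

Assume $\mathcal E$ holds. Tripling the members of a maximal disjoint family of defects, we cover the union $F$ of all defects by at most $\ell$ cubes of side $3\ell$. Each of these meets at most three of the $Y_j$. This bounds the number of dirty walls, and it gives $|F| \leq 3^d \ell^{d+1}$.

Suppose that $k_j > |F|$. For $z \in Z_j$, regard $D_j z$ as a function on $X_j$ supported on wall $j$, and let $u = R_{X_j} D_j z$. By \eref{schur}, $u$ equals $z$ on wall $j$. By counting dimensions, we can choose $z$ with $\|z\| = 1$ such that $u$ vanishes on $F \cap X_j$. \lref{geometric}(1) gives $n^{-1/2} \leq \|u\|_\infty \leq e^\ell \eta$, which is false for large $\ell$.
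\end{proof}

\subsection{Key lemma}

For $0 \leq j \leq J$, let $\mathcal F_j$ be the $\sigma$-algebra generated by the potential on all the slabs and on walls $1, \dots, j$. Both $D_j$ and the event that wall $j$ is clean are $\mathcal F_j$-measurable.

\begin{lemma}
\label{l.key}
If wall $j$ is clean, then $k_j \leq k_{j-1}$. Moreover,
\begin{equation*}
\P[\mbox{wall $j$ is clean and } k_j = k_{j-1} \geq 1 \,|\, \mathcal F_{j-1}] \leq 2/3.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto $Z_{j-1}$ and let
\begin{equation*}
P = T_{j-1}^* D_{j-1}^{-1} \Pi \, T_{j-1},
\end{equation*}
with $P = 0$ when $j = 1$. This matrix is symmetric and $\mathcal F_{j-1}$-measurable, and its rank is at most $k_{j-1}$.

Suppose wall $j$ is clean. Since $\|D_{j-1}^{-1} (I - \Pi)\| \leq \eta^{-1}$, we see from \eref{riccati} and \eref{clean} that $\|A_j - P - D_j\| \leq \eta$. For $z \in Z_j$, this gives $\|A_j z - P z\| \leq 2 \eta \|z\|$, and therefore
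\begin{equation}
\label{e.fixed}
\|z - A_j^{-1} P z\| \leq 2 \theta \eta \|z\| \leq \tfrac12 \|z\|.
\end{equation}
Thus $P$ is injective on $Z_j$, and $k_j \leq \rank P \leq k_{j-1}$.

For the second assertion, condition on $\mathcal F_{j-1}$. We may assume $P \neq 0$, since otherwise the event is empty. Fix a unit vector $f$ and a number $\mu \neq 0$ with $P f = \mu f$.

\begin{claim}
If wall $j$ is clean and $k_j = k_{j-1}$, then $|\langle f, A_j^{-1} f \rangle - \mu^{-1}| \leq 4 \theta^2 \eta$.
\end{claim}

In this case $\dim Z_j = \rank P$, so $P Z_j$ is the whole range of $P$. Choose $z \in Z_j$ with $P z = f$. Then $\mu \langle f, z \rangle = \langle f, P z \rangle = 1$. From \eref{fixed} we get first $\|z\| \leq 2 \|A_j^{-1} f\| \leq 2\theta$ and then $\|z - A_j^{-1} f\| \leq 4 \theta^2 \eta$. Taking the inner product with $f$ proves the claim.

Under our conditioning, $A_j = B + \delta \diag(v)$, where $B$ is fixed and the potential $v$ on wall $j$ is uniform on $\{0,1\}^n$. Let $\mathcal A$ be the set of $v$ for which wall $j$ is clean and $k_j = k_{j-1}$. We apply \lref{anti} with $t = \mu^{-1}$. Hypothesis (4) holds because \eref{clean} survives one flip. Hypothesis (5) follows from the claim, since $\rho \geq e^{-C \ell \log \ell} \geq 4 \theta^2 \eta$.
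\end{proof}

\subsection{Counting argument}

It remains to show that resonances disappear quickly, and that solutions grow where there are none.

\begin{proof}[Proof of \tref{growth}]
Call $j \in \{1, \dots, J\}$ a trial if $k_{j-1} \geq 1$. A trial is a success if wall $j$ is dirty or $k_j < k_{j-1}$. Let $N$ be the number of trials and $N'$ the number of successes.

\begin{claim}
With probability at least $1 - 2e^{-\ell}$, the event $\mathcal E$ holds and $N \leq \ell^{d+3}$.
\end{claim}

Whether $j$ is a trial is decided by $\mathcal F_{j-1}$. By \lref{key}, a trial succeeds with conditional probability at least $1/3$. Since $\frac65 (\frac23 + \frac13 \cdot \frac12) = 1$, conditioning successively on $\mathcal F_{J-1}, \dots, \mathcal F_0$ gives
\begin{equation*}
\E \left[ (6/5)^N 2^{-N'} \right] \leq 1.
\end{equation*}
On $\mathcal E$, the nonnegative integers $k_j$ start from $0$ and increase at most $3\ell$ times, each time by at most $3^d \ell^{d+1}$. They can therefore decrease at most $C \ell^{d+2}$ times, and so $N' \leq C \ell^{d+2}$. By Markov's inequality,
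\begin{equation*}
\P[\mathcal E \mbox{ and } N > \ell^{d+3}] \leq 2^{C \ell^{d+2}} (5/6)^{\ell^{d+3}} \leq e^{-\ell}.
\end{equation*}
Together with \lref{defects}, this proves the claim.

\begin{claim}
\label{cl.growth}
If wall $j$ is clean and $j$ is not a trial, then $\|U_{jw}\| \leq e^{-\tilde m w} \|U_{(j+1)w}\|$ for every solution with $u_0 = 0$.
\end{claim}

By \lref{key} we have $k_j = 0$, so $\|D_j^{-1}\| \leq \eta^{-1}$. Now \eref{step} and \eref{clean} give $\|u_{jw}\| \leq \eta^{-1} \theta e^{-mw} \|u_{(j+1)w}\|$. Using \eref{slab} to bound $u_{jw+1}$, we obtain
\begin{equation*}
\|U_{jw}\| \leq 3 \theta^2 \eta^{-1} e^{-mw} \|U_{(j+1)w}\|.
\end{equation*}
This suffices, because $3 \theta^2 \eta^{-1} \leq e^{2\ell^2}$ and $(m - \tilde m) w = \frac16 \ell^{11/4}$.

On the event in the first claim, \clref{growth} applies to all but $\ell^{d+3} + 3\ell$ of the indices $j$. Given $r \leq s$, use it on each such interval $[jw,(j+1)w]$ contained in $[r,s]$. The rest of $[r,s]$ has total length at most $C \ell^{d+3} w = C \ell^{d+6}$, and there we use \eref{apriori}. Since $\tilde m \leq 1$, the product of these bounds gives the theorem.
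\end{proof}

\section{Principal eigenvalue}
\label{s.principal}

The induction starts from the usual Lifshitz tail argument, for which a crude bound on the lowest eigenvalue is enough. Only here do we need the energy to be near the edge.

\begin{lemma}
\label{l.base}
If $C \leq L \leq \ep^{-4}$, then $p_L \leq e^{-L^\kappa}$.
\end{lemma}

\begin{proof}
Let $Q$ be an $L$-cube and $s = \lceil L^{1/(5d+5)} \rceil$, so that $s^d \geq L^{1/10}$. Outside an event of probability at most $L^d 2^{-s^d} \leq e^{-L^\kappa}$, every $s$-cube in $Q$ contains a site where $V = 1$. We show that $Q$ is then good.

Join each $x \in Q$ to a site $y$ with $V_y = 1$ by a path $\gamma$ of at most $ds$ edges inside an $s$-cube of $Q$. For $u : Q \to \R$, the Cauchy--Schwarz inequality gives
\begin{equation*}
u(x)^2 \leq (ds+1) \Big( V_y u(y)^2 + \sum_{\{z,z'\} \in \gamma} (u(z) - u(z'))^2 \Big).
\end{equation*}
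Each site and each edge is used for at most $(2s)^d$ points $x$. Summing over $x$ gives $\|u\|^2 \leq C s^{d+1} \langle u, H_Q u \rangle$. Since $0 \leq E \leq \ep \leq L^{-1/4}$, we conclude that
\begin{equation*}
c L^{-1/5} \leq H_Q - E \leq 4d + \delta.
\end{equation*}
Hence $W = I - (4d+\delta)^{-1} (H_Q - E)$ has norm at most $1 - c L^{-1/5}$. Moreover, $W^k(x,y) = 0$ for $k < |x-y|$. The Neumann series gives
\begin{equation*}
|R_Q(x,y)| \leq \sum_{k \geq |x-y|} \|W\|^k \leq C L^{1/5} e^{-c L^{-1/5} |x-y|}.
\end{equation*}
As $\ep + L^{-1/4} \leq 2 L^{-1/4}$ and $L$ is large, $Q$ is good.
\end{proof}

\section{Multiscale analysis}
\label{s.multiscale}

A column of the resolvent is made by gluing a solution that vanishes on the left to one that vanishes on the right. If the column were very large, these two solutions would be nearly equal relative to their size. This is impossible when they grow in opposite directions.

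\begin{lemma}
\label{l.induction}
If
\begin{enumerate}
\item $\ell \geq C$ and $\ell^a \leq L < (\ell+1)^a$
\item $p_\ell \leq e^{-\ell^\kappa}$,
\end{enumerate}
then $p_L \leq e^{-L^\kappa}$.
\end{lemma}

\begin{proof}
Let $Q = \{1, \dots, L\}^d$, and let $b = C \ell^{d+6}$ be the constant term in the exponent in \tref{growth}. By symmetry, that theorem applies starting from any of the $2d$ faces of $Q$. All $2d$ conclusions hold outside an event of probability at most $4d e^{-\ell} \leq e^{-L^\kappa}$. We assume they do, and show that $Q$ is good.

Fix $y \in Q$, let $q = y_1$, and let $u = R_Q(\cdot,y)$, with $u_0 = u_{L+1} = 0$. Then \eref{recursion} holds for $r \neq q$, while $h_q u_q - u_{q-1} - u_{q+1}$ is a unit vector. Let $u^-$ be the solution that agrees with $u$ for $r \leq q$, and let $u^+$ be the solution that agrees with $u$ for $r \geq q$. Our assumption gives
\begin{equation}
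\label{e.both}
\|U^-_r\| \leq e^{b - \tilde m (s-r)} \|U^-_s\| \quad \mbox{and} \quad \|U^+_s\| \leq e^{b - \tilde m (s-r)} \|U^+_r\|
\end{equation}
for $0 \leq r \leq s \leq L$. Put
\begin{equation*}
M = \max \{ \|U^-_q\|, \|U^+_q\| \} \quad \mbox{and} \quad t = \lceil (b+1)/\tilde m \rceil \leq C \ell^{d + 25/4}.
\end{equation*}

\begin{claim}
$M \leq 2 + e^{Ct}$.
\end{claim}

We have $\|U^-_q - U^+_q\| = 1$, so both vectors have norm at least $M - 1$. Since $t \leq L/2$, there is an $r \in [0,L]$ with $|r - q| = t$. By \eref{both}, one of $U^-_r$ and $U^+_r$ has norm at least $2(M-1)$, and the other has norm at most $M$. On the other hand, \eref{apriori} applied to the solution $u^- - u^+$ gives $\|U^-_r - U^+_r\| \leq e^{Ct}$. This proves the claim.

Combining the claim with \eref{both} and $\sqrt L \geq \ell^{d+7}$, we obtain
\begin{equation*}
|R_Q(x,y)| \leq M e^{b - \tilde m |x_1 - y_1|} \leq e^{\sqrt L - \tilde m |x_1 - y_1|}.
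\end{equation*}
The same bound holds with any other coordinate in place of the first. Since $|x-y| = \max_i |x_i - y_i|$ and $\tilde m \geq \ep + L^{-1/4}$, the cube $Q$ is good.
\end{proof}

\begin{proof}[Proof of \tref{main}]
Choose an integer $\alpha \geq 2$ larger than the constants in the hypotheses of Lemmas \ref{l.base} and \ref{l.induction}. These constants do not depend on $\ep$, so we may set $\ep = \alpha^{-a/4}$. \lref{base} gives $p_L \leq e^{-L^\kappa}$ for $\alpha \leq L \leq \alpha^a$. If $L > \alpha^a$, then $\ell = \lfloor L^{1/a} \rfloor$ lies in $[\alpha,L)$, so the same bound follows from \lref{induction} by induction. This proves the theorem for all but countably many $E \in [0,\ep]$.

Any remaining $E$ is a limit of energies $E_i$ for which the theorem holds. By Fatou's lemma, with probability at least $1 - e^{-L^\kappa}$ the resolvent bound on $Q$ holds for infinitely many $i$. These $E_i$ are at distance at least $L^{-d} e^{-\sqrt L}$ from the spectrum of $H_Q$. Hence $H_Q - E$ is invertible and the bound passes to the limit.
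\end{proof}

\section{Localization}
\label{s.localization}

\tref{main} concerns a fixed energy, whereas an eigenvalue depends on the potential. We first show that any generalized eigenvalue is close to an eigenvalue of a cube around the origin. We then apply \tref{main}, at that eigenvalue, to the independent potential farther out.

\begin{proof}[Proof of \tref{localization}]
Take $\ep$ from \tref{main}, and let $\ell$ be a large integer. Write $B_r(x) = \{ y : |y-x| \leq r \}$ and $B_r = B_r(0)$. Call $x$ regular at $E \in [0,\ep]$ if the cube $B_\ell(x)$ satisfies the resolvent bound of \tref{main} at the energy $E$. This fails with probability at most $e^{-\ell^\kappa}$. If $x$ is regular at $E$ and $H \psi = \lambda \psi$, then \eref{identity} gives
\begin{equation}
\label{e.regular}
|\psi(x)| \leq e^{2 \sqrt \ell} \left( |\lambda - E| + e^{-\ep \ell} \right) \max_{B_{\ell+1}(x)} |\psi|.
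\end{equation}
Let $\Sigma_\ell \subseteq [0,\ep]$ be the set of numbers $\min \{ \mu, \ep \}$, where $\mu$ is an eigenvalue of $H_{B_r}$ for some integer $r \leq 3\ell^2$.

\begin{claim}
Almost surely, the following hold for all large $\ell$.
\begin{enumerate}
\item For each $E \in [0,\ep] \cap e^{-\ell} \Z$, there is an integer $r \in [\ell, 3\ell^2]$ such that all $x$ with $|x| = r+1$ are regular at $E$.
\item For each $E \in \Sigma_\ell$, all $x$ with $4\ell^2 \leq |x| \leq 9\ell^2$ are regular at $E$.
\end{enumerate}
\end{claim}

For (1), fix $E$ and try the radii $r = 3\ell, 6\ell, \dots, 3\ell^2$. These $\ell$ attempts depend on disjoint sets of sites, and each fails with probability at most $\ell^C e^{-\ell^\kappa} \leq e^{-2}$. Thus (1) fails with probability at most $(e^\ell + 1) e^{-2\ell}$. For (2), condition on the potential in $B_{3\ell^2}$. This determines $\Sigma_\ell$, which has at most $\ell^C$ elements. The cubes $B_\ell(x)$ in (2) are disjoint from $B_{3\ell^2}$, so (2) fails with probability at most $\ell^C e^{-\ell^\kappa}$. The Borel--Cantelli lemma gives the claim.

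Fix a potential for which the claim holds. Suppose $\psi \neq 0$ is polynomially bounded and $H \psi = \lambda \psi$ with $\lambda \in [0,\ep]$. Let $\ell$ be large, depending on $V$ and $\psi$.

Choose $E$ as in (1) with $|\lambda - E| \leq e^{-\ell}$, and let $r$ be the corresponding radius. By \eref{regular}, $|\psi(x)| \leq e^{-\ep \ell/2}$ when $|x| = r+1$. The restriction $\psi'$ of $\psi$ to $B_r$ therefore satisfies $\|(H_{B_r} - \lambda) \psi'\| \leq \ell^C e^{-\ep \ell/2}$. Since $r \geq \ell$, the norm of $\psi'$ is bounded below independently of $\ell$. It follows that some $E' \in \Sigma_\ell$ satisfies $|\lambda - E'| \leq e^{-\ep \ell/3}$.

Now (2) and \eref{regular} at the energy $E'$ give
\begin{equation*}
|\psi(x)| \leq e^{-\ep \ell/4} \max_{B_{\ell+1}(x)} |\psi| \quad \mbox{for } 4\ell^2 \leq |x| \leq 9\ell^2.
\end{equation*}
If $6\ell^2 \leq |x| \leq 7\ell^2$, then we can iterate this $\ell$ times to obtain
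\begin{equation*}
|\psi(x)| \leq e^{-\ep \ell^2/4} \max_{B_{9\ell^2}} |\psi| \leq e^{-\ep |x|/30}.
\end{equation*}
As $\ell$ ranges over the large integers, these annuli cover all but finitely many sites. Hence $\psi$ decays exponentially.
\end{proof}

\end{document}
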